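\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ii}{\mathrm{i}}

\title{A Feit--Higman theorem for regular near polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ denote a distance-regular near $2d$-gon with intersection number $a_1>0$. We show that if $d$ exceeds an absolute constant, then $\Gamma$ is a Hamming graph or a dual polar graph. Nothing is assumed about $c_2$, the girth, the valency or the $Q$-polynomial property. In particular, the thick regular near $2d$-gons with $c_2=1$ have bounded diameter.
\end{abstract}

\section{Introduction}

Let $\Gamma$ denote a regular near $2d$-gon which is thick, meaning that $a_1>0$ (the terms are defined in Section~\ref{pre}). Let $h$ denote the largest integer with $c_h=1$. The case $d=h+1$ is that of the generalized polygons, where Feit and Higman \cite{fh} showed $d\le6$. The only known examples of unbounded diameter are the Hamming graphs and the dual polar graphs, and several theorems characterize them under an extra hypothesis.

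By work of Cameron \cite{cam}, Brouwer and Wilbrink \cite{bw} and De Bruyn \cite{db}, it suffices that $d\ge4$ and either $c_2\ge3$ or $(c_2,c_3)=(2,3)$. For $d\ge3$ and $c_2>1$, Terwilliger and Weng \cite{tw} proved that the second largest eigenvalue satisfies
\begin{equation}\label{tw}
\theta_1\le\frac{k-a_1-c_2}{c_2-1}.
\end{equation}
They showed that equality characterizes the two families, as does the $Q$-polynomial property with respect to $\theta_1$. Less is known for $c_2=1$. Hiraki \cite{hir} bounded $h$ when $d\ge2h+1$, and conjectured that $h=1$ when $d>2h+1$; see \cite[Section~9.6]{dkt}. These results do not bound the diameter when $c_2=1$. We prove that for large diameter no extra hypothesis is needed.

\begin{thm}\label{main}
There exists an absolute constant $d_0$ with the following property. Let $\Gamma$ denote a regular near $2d$-gon with $a_1>0$ and $d\ge d_0$. Then $\Gamma$ is a Hamming graph or a dual polar graph. In particular $c_2>1$, the graph $\Gamma$ is $Q$-polynomial, and equality holds in (\ref{tw}).
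\end{thm}

This proves Hiraki's conjecture for near $2d$-gons of large diameter, and it also covers the range $d\le2h$. The hypothesis $a_1>0$ is necessary, since every bipartite distance-regular graph is a near $2d$-gon. We do not compute $d_0$, and we do not treat near $(2d+1)$-gons.

For bounded $h$ we use Hiraki's convex subspaces. In Section~\ref{convex} we show that their characteristic vectors span too small a space to contain the eigenspaces that they must contain. The remaining sections bound $h$. If the lines are long compared with $h$, a counting argument produces a generalized polygon inside $\Gamma$ (Section~\ref{long}). Otherwise the valency is polynomial in $h$. We then show that the $c_i$ cannot stay constant in the relevant range (Section~\ref{runs}), and that $\Gamma$ has too many eigenvalues of bounded degree on a transcendental curve (Section~\ref{eig}). The use of conjugate eigenvalues goes back to \cite{fh}. The last step adapts the method of Bombieri and Pila \cite{bp}, in the auxiliary polynomial form used by Masser \cite{mas}.

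\section{Preliminaries}\label{pre}

We collect here our notation and the results that we quote. General references are \cite{bcn,dkt}.

Let $\Gamma$ denote a distance-regular graph with vertex set $X$, distance function $\partial$, diameter $d\ge2$, valency $k$ and intersection numbers $a_i,b_i,c_i$. Write $\Gamma_i(x)$ for the set of vertices at distance $i$ from $x$, and $k_i=|\Gamma_i(x)|$. We call $\Gamma$ a {\it regular near $2d$-gon} whenever it has no induced $K_{1,2,1}$ and $a_i=a_1c_i$ for $0\le i\le d$. The maximal cliques are then called {\it lines}, and each line has a unique vertex nearest to any given vertex. Each line has $s+1$ vertices and each vertex is on $T=t+1$ lines, where
$$k=sT,\qquad a_i=(s-1)c_i,\qquad b_i=s(T-c_i),\qquad c_d=T .$$
{\it Throughout the paper $\Gamma$ is a regular near $2d$-gon with $s\ge2$.} The {\it head} $h$ is defined by $c_h=1<c_{h+1}$.

Let $k=\theta_0>\cdots>\theta_d$ denote the eigenvalues. The {\it cosine sequence} of an eigenvalue $\theta$ satisfies $\sigma_0=1$ and
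\begin{equation}\label{rec}
c_j\sigma_{j-1}+a_j\sigma_j+b_j\sigma_{j+1}=\theta\sigma_j\qquad(0\le j\le d).
\end{equation}
For arbitrary $\theta$ we define $\sigma_0,\ldots,\sigma_d$ by the equations with $j<d$. The primitive idempotent of an eigenvalue $\theta$ has $xy$ entry $m(\theta)|X|^{-1}\sigma_{\partial(x,y)}$, where the multiplicity is
\begin{equation}\label{mult}
m(\theta)=|X|\Big/\sum_{j=0}^dk_j\sigma_j^2 .
\end{equation}
Algebraically conjugate eigenvalues have the same multiplicity. We have $\theta_d=-T$, with cosines $(-1/s)^j$. The corresponding idempotent $E_d$ annihilates the characteristic vector of every line.

Let $S(x,y)$ denote the set of lines through $x$ whose vertex nearest to $y$ is not $x$. It has $c_{\partial(x,y)}$ elements. Call a path {\it reduced} whenever consecutive edges lie on distinct lines. A reduced path of length at most $h+1$ is a geodesic.

By \cite[Lemma~1]{bw}, two lines $M,\ell$ are related in one of two ways. Either there are $x\in M$, $y\in\ell$ with $\partial(u,v)=\partial(u,x)+\partial(x,y)+\partial(y,v)$ for all $u\in M$, $v\in\ell$; or every vertex of each line has the same distance $j$ from the other line. In the second case the lines are {\it parallel at distance $j$}, the nearest vertex maps are mutually inverse bijections, and $c_{j+1}>c_j$.

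\begin{lem}\label{basic}
\begin{enumerate}
\item[(i)] If $y,y'$ are adjacent and $\partial(x,y)=\partial(x,y')$, then $S(x,y)=S(x,y')$.
\item[(ii)] Let $\partial(x,y)=h+1$ and $\ell\in S(y,x)$. Exactly one geodesic from $x$ to $y$ ends along $\ell$. Every line of $S(x,y)$, except the first line of this geodesic, is parallel to $\ell$ at distance $h$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $M\in S(x,y)$. If $M$ is not parallel to the line $yy'$, then $y,y'$ have the same nearest vertex on $M$. If it is parallel, then $y,y'$ have the same distance from $M$. In both cases $M\in S(x,y')$.

(ii) Geodesics of length $h$ are unique. If $M\in S(x,y)$ is not parallel to $\ell$, then the closest pair of vertices of $M,\ell$ lies on a geodesic from $x$ to $y$.
\end{proof}

Sharper forms of the next lemma are given in \cite{hk,van}.

\begin{lem}\label{size}
We have $T\le s^{2d}$ and $t\le s^{4d/h}$.
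\end{lem}

\begin{proof}
By (\ref{mult}), $m(\theta_d)\le s^{2d}$. Fix $x$ and put $r=\lfloor(h+1)/2\rfloor$. There are $T(st)^{r-1}$ lines at distance $r-1$ from $x$. On each of them choose distinct $u,u'\in\Gamma_r(x)$, and take the difference of columns $u,u'$ of $E_d$. If $v\in\Gamma_r(x)$ is on another of these lines, then $u,u'$ are joined to $v$ by reduced paths of the same length, at most $h+1$. So the chosen vectors are nonzero and mutually orthogonal. Hence $T(st)^{r-1}\le s^{2d}$.
\end{proof}

A {\it convex subspace} (or strongly closed subgraph) is a set $\Delta\subseteq X$ that contains every geodesic between two of its vertices and every line that meets it twice. If $u\notin\Delta$ is adjacent to $x\in\Delta$, then the line $ux$ is not in $S(x,w)$ for any $w\in\Delta$. So
\begin{equation}\label{gate}
\partial(u,w)=1+\partial(x,w)\qquad(w\in\Delta).
\end{equation}

We will use four known theorems.

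\begin{thm}\label{known}(\cite{bw,cam,db}; see \cite[Theorem~9.11]{dkt})
Suppose $d\ge4$, and either $c_2\ge3$ or $(c_2,c_3)=(2,3)$. Then $\Gamma$ is a Hamming graph or a dual polar graph.
\end{thm}

\begin{thm}\label{hiraki}(\cite[Theorem~1.1]{hir}; see \cite[Proposition~11.3]{dkt})
Suppose $h<j\le d-h$ and $c_{j-1}<c_j$. Then any two vertices at distance $j$ lie in a convex subspace of diameter $j$.
\end{thm}

\begin{thm}\label{feit}(\cite{fh}; see \cite[Theorem~6.5.1]{bcn})
If $d=h+1$, then $h\le5$.
\end{thm}

\begin{thm}\label{bdkm}(\cite{bdkm})
For each $k\ge3$ there are finitely many distance-regular graphs of valency $k$.
\end{thm}

\section{The case of small head}\label{convex}

In this section we bound the diameter when $h\le5$ and Theorem~\ref{known} does not apply. The first two lemmas are of a familiar kind; compare \cite{bw,hir,weng}.

\begin{lem}\label{tower}
Let $h<j\le d-h$. Then $c_{j-1}<c_j$. If $\partial(x,y)=j$, then the smallest convex subspace $\Delta(x,y)$ containing $x,y$ is the only one of diameter $j$ that contains them. It is a regular near $2j$-gon with intersection numbers $c_1,\ldots,c_j$. In particular, $d>2h$ implies $h\le5$.
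\end{lem}

\begin{proof}
We use induction on $j$, assuming $c_{j-1}<c_j$; this holds for $j=h+1$. By Theorem~\ref{hiraki} there is a convex subspace $\Delta\ni x,y$ of diameter $j$. Let $x',y'\in\Delta(x,y)$ be at distance $j$. The lines of $\Delta$ through $x'$ are exactly those of $S(x',y')$, and they lie in $\Delta(x,y)$. A neighbour $x''\in\Delta$ of $x'$ is at distance $j$ from $y'$, or else from a vertex on a line of $S(y',x')\setminus S(y',x'')$. By connectivity $\Delta=\Delta(x,y)$, and each vertex of $\Delta$ is on $c_j$ lines of $\Delta$.

Suppose $c_{j+1}=c_j$. Choose a neighbour $u$ of $x$ in $\Gamma_{j+1}(y)$, and a neighbour $x'\ne x$ of $u$ in $\Gamma_j(y)$. Since $s\ge2$, we can construct step by step a geodesic $y=y_0,\ldots,y_j$ in $\Delta\cap\Gamma_j(x)$. By (\ref{gate}), $\partial(u,y_a)=j+1$ for all $a$. If $\partial(x',y_a)=j$, then $S(y_a,x')=S(y_a,u)=S(y_a,x)$. So the line $y_ay_{a+1}$ is in $S(y_a,x')$ and has the same nearest vertex to $x'$, $u$ and $x$. Hence $\partial(x',y_{a+1})=j$. By induction the geodesic lies in $\Delta(x',y)$, so $\Delta(x',y)=\Delta(y_0,y_j)=\Delta$. Now $x'\in\Delta$ contradicts (\ref{gate}).

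For the last assertion, apply Theorem~\ref{feit} to a subspace of diameter $h+1$.
\end{proof}

Put $e_j=c_{j+1}-c_j$ and, for $h<j<d-h$, put $q_j=e_j/e_{j-1}$.

\begin{lem}\label{fisher}
For $h<j\le d-h-2$, the number $q_j$ is a positive integer and $q_j\le q_{j+1}$.
\end{lem}

\begin{proof}
Fix $x,y$ at distance $j-1$, and a convex subspace $\Omega\ni x,y$ of diameter $j+2$. Among the convex subspaces of $\Omega$ containing $x,y$, call those of diameter $j$ points and those of diameter $j+1$ blocks. The points partition the lines of $\Omega$ through $y$ outside $S(y,x)$ into classes of size $e_{j-1}$. Let $\Delta(x,y')$ and $\Delta(x',y)$ be distinct points, with $x'$ adjacent to $x$ and $y'$ adjacent to $y$. By (\ref{gate}), $\partial(x',y')=j+1$, so $\Delta(x',y')$ is the unique block containing both. We obtain a $2$-design with block size $1+q_j$ and replication number $1+q_{j+1}>1$. The result follows from Fisher's inequality.
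\end{proof}

For the rest of this section assume
\begin{equation}\label{bad}
h\le5,\quad\text{and either }\ c_2=1\ \text{ or }\ c_2=2,\ c_3>3 .
\end{equation}
We work inside a convex subspace $\Omega$ of diameter $r$, where $21\le r<d-h$. The symbols $T=c_r$, $k$, $k_j$, $b_j$, $\theta_j$ now refer to $\Omega$. A {\it hyperplane} is a convex subspace of $\Omega$ of diameter $r-1$.

\begin{lem}\label{hyper}
With the above notation, the following hold.
\begin{enumerate}
\item[(i)] $q_{20}\ge\max(2,s^{1/26})$.
\item[(ii)] Some eigenvalue $\theta_j$ of $\Omega$ with $2\le j\le r-1$ has multiplicity at most $3rs\,q_{r-1}^{2r}$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $e=e_{r-1}$ and $q=q_{r-1}$, and let $\Delta$ be a hyperplane. By Lemma~\ref{fisher}, $e_j\le e$ for $j<r$, so $T\le re$. Put
$$\Pi=\prod_{j=0}^{r-2}\frac{T-c_{j+1}}{c_{r-1}-c_j}.$$
Every factor is at least $1$. Writing numerators and denominators as sums of the $e_l$, we see that the factors with $j\ge h$ are at most $q$. The others are at most $(T-1)/(c_{r-1}-1)\le q+1/(r-1-h)$. Hence $\Pi\le\frac75q^{r-1}$.

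Put $\lambda_j=s^j\prod_{l=1}^j(T-c_l)/c_l$. Then $k_j=\lambda_j+s\lambda_{j-1}$ for $j\ge1$, so $|\Omega|=(1+s)\sum_{j<r}\lambda_j$. The ratio of $\lambda_j$ to the $j$th valency of $\Delta$ is a partial product of $\Pi$. Therefore
\begin{equation}\label{up}
|\Omega|/|\Delta|\le(1+s)\Pi\le\tfrac75(1+s)q^{r-1}.
\end{equation}

Exactly $se|\Delta|$ vertices of $\Omega\setminus\Delta$ are adjacent to $\Delta$. Let $u$ be one of them, adjacent to $x\in\Delta$. Suppose a line through $u$ other than $ux$ contains a second such vertex. By (\ref{gate}) it is parallel at distance $1$ to a line of $\Delta$ through $x$. There are at most $(c_2-1)c_{r-1}$ such lines through $u$. So at least $f=T-1-(c_2-1)c_{r-1}$ lines through $u$ have $s$ vertices at distance $2$ from $\Delta$. If $c_2=2$, then $q_2\ge2$ and $f=e-1$. Thus $f\ge1$ in both cases of (\ref{bad}). A vertex at distance $2$ from $\Delta$ has at most one neighbour adjacent to $\Delta$ on each of its lines. Hence
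\begin{equation}\label{low}
|\Omega|/|\Delta|\ge1+se+s^2ef/T .
\end{equation}

(i) Take $r=21$. If $q=1$, then $c_2=1$, and (\ref{low}) is at least $1+s+s^2/2\ge\frac53(1+s)$. This contradicts (\ref{up}), so $q\ge2$. In general $ef/T\ge1/21$, so (\ref{up}) and (\ref{low}) give $q^{20}\ge s/45$. Hence $q^{26}\ge s$.

(ii) Let $W$ denote the span of the characteristic vectors $\chi_\Delta$ of the hyperplanes. Each vertex lies in $\Pi T/e\le r\Pi$ hyperplanes, so $\dim W\le3rsq^{2r}$ by (\ref{up}). The number of hyperplanes containing $x,y$ depends only on $j=\partial(x,y)$. To see this for $j<r$, count the $z$ with $\partial(x,z)=r-1$ and $\partial(y,z)=r-1-j$; each lies in exactly one such hyperplane. So $\sum\chi_\Delta\chi_\Delta^{\,t}$ is in the Bose--Mesner algebra of $\Omega$, and its column space $W$ is a sum of eigenspaces.

Some vertex is at distance $2$ from $\Delta$, so $\chi_\Delta$ has nonzero components in at least three eigenspaces. It has no component for $\theta_r=-T$, because $c_{r-1}\chi_\Delta$ is a sum of characteristic vectors of lines. The result follows.
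\end{proof}

\begin{prop}\label{small}
If (\ref{bad}) holds, then $d$ is bounded by an absolute constant.
\end{prop}

\begin{proof}
Fix $0<\epsilon\le1/54$ such that, for all $s\ge2$, both $\min(0.98,3s^{-1/54})$ and $1.5/s$ are at most $s^{-2\epsilon}$. Choose an integer $L$ large in terms of $\epsilon$, and then $r_0$ large in terms of $L$. All indices below are bounded in terms of $r_0$, and we assume that $d$ is large enough for them to be admissible.

For $j\ge20$, Lemma~\ref{size} applied to a subspace of diameter $2j+1$ gives $q_j^j\le e_{2j}\le s^{4j+2}$. So $q_j\le s^5$. Since the $q_j$ are nondecreasing, there is an $r$ with $r_0\le r\le r_0+50L/\epsilon$ and $q_{r-1}\le s^{\epsilon/4}q_{r-1-2L}$. Put $p=(1-22\cdot2^{-L})q_{r-1-2L}$. By Lemma~\ref{hyper}(i),
$$p\ge1.999,\qquad s^{1/27}\le p\le s^5,\qquad q_{r-1}\le s^{\epsilon/2}p .$$
For $l\ge20$ we have $c_{l+1}\le22e_l$. So for $r-L\le j<r$ we get $c_{j-L}\le22\cdot2^{-L}c_j$, and
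\begin{equation}\label{growth}
c_{j+1}\ge q_{r-1-2L}(c_j-c_{j-L})\ge pc_j .
\end{equation}
Take $\Omega$ of diameter $r$. We claim that
\begin{equation}\label{theta}
|\theta_j|\le s^{-2\epsilon}k/p\qquad(2\le j\le r-1).
\end{equation}

Given an eigenvalue $\theta\ne k,-T$, put $z_j=\sigma_{j-1}+(s-1)\sigma_j-s\sigma_{j+1}$. Then (\ref{rec}) reads $c_jz_j=\theta\sigma_j-k\sigma_{j+1}$. Hence $z_1=(k-\theta)(\theta+T)/(k(T-1))\ne0$, and
$$\theta z_j=c_{j-1}z_{j-1}+(s-1)c_jz_j+s(T-c_{j+1})z_{j+1}\qquad(1\le j\le r-1).$$
So $\theta_1,\ldots,\theta_{r-1}$ are the eigenvalues of the symmetric tridiagonal matrix with diagonal entries $(s-1)c_j$ and off-diagonal entries $\beta_j=\sqrt{sc_j(T-c_{j+1})}$.

By interlacing, $\theta_2$ is at most the largest row sum that remains after deleting the last row and column. By (\ref{growth}),
$$\frac{p\theta_2}{k}\le\max\Big(\frac{s-1}{sp}+\frac1{\sqrt{sp}},\ \ \frac{s-1}{sp^2}+\frac1{p\sqrt s}+\frac1{\sqrt{sp}}\Big)\le\min\Big(0.98,\frac3{\sqrt p}\Big).$$
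To bound the quadratic form from below, use
$$2\beta_j|v_jv_{j+1}|\le(Tc_j/c_{j+1}-c_j)v_j^2+sc_{j+1}v_{j+1}^2$$
for $j\ge r-L$, and $\beta_j\le T\sqrt s\,p^{-L/2}$ for smaller $j$. This gives $\theta_{r-1}\ge-T/p-2T\sqrt s\,p^{-L/2}\ge-1.5\,T/p$. So (\ref{theta}) holds.

Let $\theta$ be the eigenvalue from Lemma~\ref{hyper}(ii), and put $\rho=s^{-\epsilon}/p$. Then $\rho^2\ge p^{-3}$ and $|\theta|\le s^{-\epsilon}\rho k$. For $j\le r-L$ we have $c_j\le Tp^{-L}$. As $L$ is large, it follows that
$$|\theta|+a_j+c_j/\rho\le b_j\rho,\qquad k_{j-1}\le\rho^2k_j\qquad(1\le j\le r-L).$$
By (\ref{rec}) and induction, $|\sigma_j|\le\rho^j$ for $j\le r-L$. For $r-L\le j<r$ we have $b_j\ge0.49k$, so $|\sigma_{j+1}|\le6\max(|\sigma_j|,|\sigma_{j-1}|)$. Thus $k_j\sigma_j^2\le36^L\rho^{2(r-L-1)}|\Omega|$ for every $j$. By (\ref{mult}) and Lemma~\ref{hyper}(ii),
$$\frac{(s^\epsilon p)^{2(r-L-1)}}{(r+1)36^L}\le3rs\,(s^{\epsilon/2}p)^{2r}.$$
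Hence $s^{\epsilon r}\le3r(r+1)s^{18L+13}$. This is false, because $s\ge2$ and $r\ge r_0$.
\end{proof}

\section{The case of long lines}\label{long}

In this section we find a generalized polygon in $\Gamma$ without assuming $d>2h$. As in \cite{bw,hir}, it is the union of the geodesics from a vertex to a component of a sphere. Put $c=c_{h+1}$, and call two vertices {\it opposite} whenever their distance is $h+1$.

\begin{lem}\label{walk}
Assume $h\ge2$ and $s\ge10(h+2)^2$. Let $x_0,x_1$ be adjacent. If two vertices opposite to both lie in the same component of $\Gamma_{h+1}(x_1)$, then they lie in the same component of $\Gamma_{h+1}(x_0)$.
\end{lem}

\begin{proof}
Let $Y$ be the component of $\Gamma_{h+1}(x_1)$ in question, and let $M$ be the line $x_0x_1$. By Lemma~\ref{basic}(i), $M\in S(x_1,y)$ for all $y\in Y$, so $\partial(x_0,y)\in\{h,h+1\}$. Let $p\in Y\cap\Gamma_h(x_0)$. By Lemma~\ref{basic}(ii) some $\ell\in S(p,x_1)$ is parallel to $M$. For any such $\ell$, the set $\ell\setminus\{p\}$ lies in one component $C(p,\ell)$ of $\Gamma_{h+1}(x_0)$. An edge of $Y$ from $p$ to a vertex opposite to $x_0$ lies on such a line. So it suffices to show that $C(p,\ell)=C(p',\ell')$ whenever $p,p'$ are equal or adjacent.

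A {\it $p$-walk} is a reduced path $x_0,x_1,\ldots,x_{h+2}$, starting with the given edge, in which $x_1,\ldots,x_{h+2}$ are opposite to $p$. There are $(c-1)(s-1)$ choices at each step. Write $\lambda_a$ for the line $x_{a-1}x_a$. The vertex $x_{h+1}$ is opposite to $x_0$. We claim that, for a uniformly random $p$-walk,
\begin{equation}\label{prob}
\Pr\big(x_{h+1}\notin C(p,\ell)\big)\le4(h+1)(h+2)/s .
\end{equation}
By Lemma~\ref{basic}(i), all but a fraction $(h+1)/(s-1)$ of the $p$-walks are $p'$-walks, and the two sets of walks have the same size. So (\ref{prob}) yields a walk with $x_{h+1}\in C(p,\ell)\cap C(p',\ell')$, which proves the lemma.

By Lemma~\ref{basic}(ii) there is an $r\in\{h+1,h+2\}$ with $\lambda_r$ parallel to $\ell$. Let $p=w_0,w_1,\ldots,w_{h+1}=x_r$ be the geodesic that starts along $\ell$. Consider the statement
$$(A_j)\qquad x_a\text{ is opposite to }w_b\text{ whenever }a\le r-j,\ b\le j,\ (a,b)\ne(0,0).$$
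Then $(A_0)$ holds. If $(A_{h+1})$ holds, then $w_1,\ldots,w_{h+1}$ is a path in $\Gamma_{h+1}(x_0)$, so $x_r$ and $x_{h+1}$ are in $C(p,\ell)$.

Suppose that $(A_j)$ holds and $(A_{j+1})$ fails, where $j\le h$. Let $\mu$ be the line $w_jw_{j+1}$. The path $x_{r-j},\ldots,x_r,w_h,\ldots,w_j$ has length $h+1$ and opposite ends, so it is the geodesic between them that ends along $\mu$. By Lemma~\ref{basic}(i), $\mu\in S(w_j,x_a)$ for $a\le r-j$, $(a,j)\ne(0,0)$. Moreover $\mu$ is parallel to $\lambda_{r-j}$. This holds by the choice of $r$ if $j=0$, and by Lemma~\ref{basic}(ii) otherwise.

Note that $w_1$ is opposite to $x_0$. So the failure of $(A_{j+1})$ means that $w_{j+1}$, which is the vertex of $\mu$ nearest to $x_{r-j}$, is also nearest to some $x_a$ with $a<r-j$. By parallelism $a\ne r-j-1$, so $r-j\ge2$.

We count the paths $x_0,\ldots,x_r$ that fail in this way. Such a path is determined by $x_2,\ldots,x_{r-j}$, by $w_1,\ldots,w_j$ and by $\mu$.
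\begin{itemize}
\item There are at most $((c-1)s)^{r-j-2}(c-1)$ choices for $x_2,\ldots,x_{r-j-1}$ and $\lambda_{r-j}$.
\item There are at most $((c-1)s)^j$ choices for $w_1,\ldots,w_j$ and $\mu$, since both lines of the geodesic at $w_b$ lie in $S(w_b,x_1)$ for $1\le b\le j$.
\item There are then at most $r$ choices for $w_{j+1}$, and by parallelism $w_{j+1}$ determines $x_{r-j}$.
\end{itemize}
Dividing by $((c-1)(s-1))^{r-1}$ gives a probability at most $(r/s)(1-1/s)^{1-r}\le2r/s$. Summing over $j$ and $r$ gives (\ref{prob}).
\end{proof}

\begin{prop}\label{longprop}
If $s\ge10(h+2)^2$, then $h\le5$.
\end{prop}

\begin{proof}
Assume $h\ge2$. For a component $Y$ of $\Gamma_{h+1}(x)$, let $\Delta_{x,Y}$ denote the union of the geodesics from $x$ to $Y$. The set $S=S(x,y)$ is the same for all $y\in Y$. Let $M\in S$ and $x'\in M\setminus\{x\}$. Using a line parallel to $M$, we find a vertex of $Y$ opposite to $x'$. By Lemma~\ref{walk}, all such vertices lie in one component $Y'$ of $\Gamma_{h+1}(x')$.

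We claim that $\Delta_{x,Y}=\Delta_{x',Y'}$. By symmetry it suffices to show that each geodesic $x=v_0,\ldots,v_{h+1}$ ending in $Y$ lies in $\Delta_{x',Y'}$. Let $\ell$ be its last line.

Suppose first that $v_1\notin M$. Then $\ell$ is parallel to $M$. All of $\ell$ lies in $Y'$, except for the vertex nearest to $x'$, and that vertex is not $v_h$. So $\ell\subseteq\Delta_{x',Y'}$, and $x',v_0,\ldots,v_h$ is a geodesic to $Y'$.

Suppose next that $v_1\in M$. The first case, applied to another geodesic, shows that $v_0,v_{h+1}\in\Delta_{x',Y'}$. If $v_1\ne x'$, then $x',v_1,\ldots,v_{h+1}$ is a geodesic from $x'$ to $v_{h+1}$. If $v_1=x'$, then so is $v_1,\ldots,v_{h+1}$. Either one extends to a geodesic from $x'$ to $Y'$. This proves the claim.

Put $\Delta=\Delta_{x,Y}$. The neighbours of $x$ in $\Delta$ are exactly its neighbours on the $c$ lines of $S$. Since $\Delta$ is connected, the claim shows that $\Delta=\Delta_{z,Z}$ for every $z\in\Delta$ and a suitable $Z$. Hence $\Delta$ is a convex subspace of diameter $h+1$ with $c$ lines on each vertex. It is a regular near $2(h+1)$-gon with head $h$, and Theorem~\ref{feit} applies.
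\end{proof}

\section{The intersection numbers for large head}\label{runs}

In this section and the next we consider a sequence of graphs $\Gamma$ with
\begin{equation}\label{seq}
h\to\infty,\qquad s\to\infty,\qquad d\le2h,\qquad k\le h^{19},
\end{equation}
and we show that no such sequence exists. We take $h$ sufficiently large. Implied constants are absolute.

Put $Q=st$ and $\theta=\theta(\phi)=s-1+2\sqrt Q\cos\phi$, and for now let $0<\phi<\pi/2$. By (\ref{rec}), the numbers $g_j=Q^{j/2}\sigma_j$ satisfy
\begin{equation}\label{headsol}
g_j=\frac{\sin(j\phi+\alpha)}{\sin\alpha}\quad(0\le j\le h+1),\qquad
\frac1{\sin^2\alpha}=\frac{s(k-\theta)(\theta+T)}{k^2\sin^2\phi},
\end{equation}
where $\alpha=\arg(g_1-e^{-\ii\phi})\in(0,\pi)$.

For real $c$, put $a(c)=(s-1)c$, $b(c)=s(T-c)$ and
$$G_c(u,v)=cu^2-(\theta-a(c))uv+b(c)v^2 .$$
If $z$ satisfies (\ref{rec}) at an index $j$ with $0<j<d$, then
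\begin{equation}\label{step}
b_jG_{c_j}(z_j,z_{j+1})=c_jG_{c_j}(z_{j-1},z_j).
\end{equation}
We have
$$\delta(c):=4c\,b(c)-(\theta-a(c))^2=(s+1)^2(c-\gamma_-)(\gamma_+-c),$$
where
\begin{equation}\label{gamma}
(s+1)^2\gamma_\pm=\Big(\sqrt{s(\theta+T)}\pm\sqrt{k-\theta}\Big)^2 .
\end{equation}
Since $\delta(1)=4Q\sin^2\phi$ and $\theta<a(T)$, we get $0\le\gamma_-<1<\gamma_+<T$. We also get $\theta-a(c)\le-2\sqrt{c\,b(c)}$ for $\gamma_+\le c\le T$. The form $G_c$ is affine in $c$ and has rank one at $c=\gamma_\pm$. So there are independent real linear forms $\xi,\eta$ with
\begin{equation}\label{pencil}
G_c=(c-\gamma_-)\xi^2+(\gamma_+-c)\eta^2 .
\end{equation}
Put $\theta'=\theta(0.45)$, $\theta''=\theta(1.55)$ and $\gamma=\gamma_+(\theta')$.

\begin{lem}\label{norun}
There is no $i$ with $h<i\le d-4$ and $c_i=c_{i+4}<\gamma$.
\end{lem}

\begin{proof}
Take the least such $i$, and put $c=c_i$. By (\ref{gamma}), $2\le c<\gamma\le(1+2\sqrt{T/s})^2$. Hence $T\ge s/25$ and $c/T=O(1/s)$.

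We first choose an eigenvalue. The $\sqrt{k_j}\,\sigma_j$ are the orthonormal polynomials for the measure that gives mass $m(\theta)/|X|$ to each eigenvalue. By (\ref{headsol}), $\sigma_h$ has at least three zeros with $0.2<\phi<0.3$, and their Christoffel numbers $(\sum_{j<h}k_j\sigma_j^2)^{-1}$ are at least $h^{-O(1)}$. By the Chebyshev--Markov--Stieltjes inequalities \cite[Section~3.41]{sz}, there is an eigenvalue $\theta$ in this range with $m(\theta)/|X|\ge h^{-O(1)}$.

Since $T\ge s/25$, the product $(k-\theta)(\theta+T)$ is increasing for $0<\phi<\pi/2$ as a function of $\theta$. So (\ref{gamma}) gives $\gamma_+(\theta)-\gamma\ge h^{-O(1)}$. By (\ref{step}) and (\ref{pencil}), the quantity
$$k_jc_jG_{c_j}(\sigma_{j-1},\sigma_j)/(\gamma_+-c_j)$$
is nondecreasing in $j$ while $c_j<\gamma_+$. At $j=1$ its numerator is $s(k-\theta)(\theta+T)/k$. Therefore
\begin{equation}\label{amp}
k_{i+2}(\sigma_{i+1}^2+\sigma_{i+2}^2)\ge h^{-O(1)} .
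\end{equation}

Fix $x_0,y_0$ at distance $i+2$. Let $U$ be the set of vertices that can be reached from $x_0$ along lines at distance $i+1$ or $i+2$ from $y_0$, and put $U_j=U\cap\Gamma_j(y_0)$. Define $V$ and $V_j$ in the same way, with $x_0,y_0$ interchanged. We claim that
\begin{equation}\label{add}
\partial(x,y)=\partial(x,y_0)+\partial(x_0,y)-(i+2)\qquad(x\in U,\ y\in V).
\end{equation}
We use induction along the two paths from $x_0$ and $y_0$. Let $M=xx'$ and $\ell=yy'$ be lines of the permitted kinds, and assume (\ref{add}) for $(x,y)$, $(x',y)$ and $(x,y')$. The distance from $y$ to $M$ is then between $i$ and $i+3$. Since $c_i=c_{i+4}$, the lines are not parallel. So $\partial(x',y')-\partial(x',y)=\partial(x,y')-\partial(x,y)$, and the claim follows.

The idempotent of $\theta$ has norm $1$, and by (\ref{add}) it is constant on $U_j\times V_{i+2}$. Hence $|U_j||V_{i+2}|\sigma_j^2\le(|X|/m(\theta))^2$. Clearly $|U_{i+1}|\ge|U_{i+2}|/k$. With (\ref{amp}) we obtain
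\begin{equation}\label{biclique}
|U_{i+2}||V_{i+2}|\le h^{O(1)}k_{i+2}.
\end{equation}

To contradict this we count geodesics from $x_0$ in $U$. Suppose such a geodesic has even length $j\le i-3$ and ends in $U_{i+2}$. We can extend it by two steps, through $U_{i+1}$ or through $U_{i+3}$, so that it again ends in $U_{i+2}$. The step away from $y_0$ has at least $s(T-2c)$ choices. The step towards $y_0$ has at least $c-c_{j+1}$ choices. So there are at least $2s(T-2c)(c-c_{j+1})$ extensions.

Let $n\in\{i-2,i-1\}$ be even. Two vertices at distance $n$ are joined by $c_1\cdots c_n$ geodesics, and $k_n\le(sT)^n/(c_1\cdots c_n)$. Applying the count to both $U$ and $V$ gives
$$\frac{|U_{i+2}||V_{i+2}|}{k_n}\ge\prod_{l=1}^n2\Big(1-\frac{2c}T\Big)\frac{c-c_l}{c_l}.$$
The factors with $l\le h$ are at least $0.9c$, and there are at least $h-1$ of them. Let $\tau\le h-1$ be the number of other factors. By the choice of $i$, each value $c_l$ with $h<l<i$ occurs at most four times. So the product of those factors is at least $\tau!/(4c)^\tau$. The whole product is therefore at least
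$$(0.9c)^{h-1-\tau}\,\tau!/5^\tau\ge1.8^{h-1}\tau!/9^\tau\ge e^{-9}\,1.8^{h-1}.$$
Since $k_{i+2}\le k^4k_n$, this contradicts (\ref{biclique}).
\end{proof}

Let $B$ denote the tridiagonal matrix with rows $(c_j,a_j,b_j)$, whose rows and columns are indexed by $h<j\le d$. It is diagonally similar to a symmetric matrix, and its eigenvalues are simple.

\begin{lem}\label{poles}
The matrix $B$ has $O(\sqrt h)$ eigenvalues in $[\theta'',\theta']$.
\end{lem}

\begin{proof}
Let $\theta\in\{\theta',\theta''\}$. If $c_j<\gamma_+$, define $\phi_j\in(0,\pi)$ by $\cos\phi_j=(\theta-a_j)/(2\sqrt{b_jc_j})$. Otherwise put $\phi_j=\pi$. We claim that the number of eigenvalues of $B$ above $\theta$ is
\begin{equation}\label{count}
\pi^{-1}\sum_{j>h}\phi_j(\theta)+O(\log h).
\end{equation}
Split $B$ into the block with $c_j<\gamma_+$ and the block with $c_j\ge\gamma_+$. By interlacing, this changes the count by $O(1)$.

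Put $\rho=\sqrt{\gamma_+/b(\gamma_+)}$. Then $G_{\gamma_+}(1,-\rho)=0$, so $\xi(1,-\rho)=0$ and $G_c(1,-\rho)\le0$ for $c\ge\gamma_+$. That is, $a_j-c_j/\rho-b_j\rho\ge\theta$ in the second block. By Gershgorin's theorem, after a diagonal scaling, all eigenvalues of that block are at least $\theta$.

For the first block, Sturm's theorem tells us to count the sign changes of the solution $z$ of (\ref{rec}) with $z_h=0$, $z_{h+1}=1$. Use the coordinates $(\sqrt{c-\gamma_-}\,\xi,\sqrt{\gamma_+-c}\,\eta)$ with $c=c_j$. By (\ref{step}), the map $(z_{j-1},z_j)\mapsto(z_j,z_{j+1})$ is a positive multiple of a rotation through $\phi_j$, always in the same sense. Passing from $c_j$ to $c_{j+1}$ changes the polar angle by at most $\pi/2$, and by at most the increment of $\log((c-\gamma_-)/(\gamma_+-c))$. For all values of $c$ except the largest, both $c-\gamma_-$ and $\gamma_+-c$ lie in $[1,k]$. So these changes total $O(\log k)$, which proves (\ref{count}).

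If $c_j\ge\gamma$, then $\phi_j(\theta'')=\phi_j(\theta')=\pi$. Suppose $c_j<\gamma$. By concavity of the sine,
$$\big(\phi_j(\theta'')-\phi_j(\theta')\big)\sin\phi_j(\theta')\le(\theta'-\theta'')/\sqrt{b_jc_j}.$$
Evaluate $\delta$ at $\theta'$, and note that $c_j-\gamma_-\ge c_j(1-\gamma_-)$. We find
$$\phi_j(\theta'')-\phi_j(\theta')=O\Big(\sqrt{\delta(1)/\delta(c_j)}\Big)=O\big(c_j^{-1/2}+(\gamma-c_j)^{-1/2}\big).$$
This difference is also at most $\pi$. There are at most $h$ indices $j$, and by Lemma~\ref{norun} each value $c_j<\gamma$ occurs at most four times. So the differences sum to $O(\sqrt h)$.
\end{proof}

\section{The eigenvalues for large head}\label{eig}

We continue to assume (\ref{seq}). Let $D(\rho)$ denote the complex disc $|\phi-1|<\rho$, and put $I=[0.95,1.05]$. We use the following standard consequence of the Jensen and Borel--Carath\'eodory inequalities. Let $F$ be holomorphic on a fixed disc, with $|F|\le e^\Lambda$ there, where $\Lambda\ge1$. Suppose $|F|\ge e^{-\Lambda}$ at some point of a fixed smaller concentric disc. Then $F$ has $O(\Lambda)$ zeros $\zeta$ in any fixed smaller concentric disc, and $F'/F=\sum(\phi-\zeta)^{-1}+O(\Lambda)$ on any fixed still smaller one.

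Let $z\ne0$ satisfy (\ref{rec}) for $h<j\le d$, and put $M(\phi)=\sqrt Q\,z_{h+1}/z_h$. The spectral decomposition of $B$ gives
$$M(\phi)=c_{h+1}\sum_l\frac{\omega_l}{2\cos\phi-y_l},\qquad\omega_l>0,\quad\sum_l\omega_l=1,$$
where the $s-1+\sqrt Q\,y_l$ are the eigenvalues of $B$. Define
$$f(\phi)=(M-e^{-\ii\phi})(g_1-e^{\ii\phi})\prod_l(2\cos\phi-y_l),$$
with the product taken over the eigenvalues in $[\theta'',\theta']$. By Lemma~\ref{poles}, $f$ is holomorphic and bounded by $e^{O(\sqrt h)}$ on $D(1/2)$. On $I$ the first two factors have modulus at least $\sin\phi$. Averaging the logarithm of the product over $I$, we find a point of $I$ where $|f|\ge e^{-O(\sqrt h)}$. So the multiset $Z$ of zeros of $f$ in $D(1/3)$ has size $O(\sqrt h)$.

These zeros lie in the open lower half-plane. Indeed, for $\operatorname{Im}\phi\ge0$ we have $\operatorname{Im}M\ge0>\operatorname{Im}e^{-\ii\phi}$, and the zeros of the product cancel simple poles of $M$. Also $g_1=e^{\ii\phi}$ would force $\theta\in\{k,-T\}$, which does not happen on $D(1/2)$.

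For real $\phi$ put $J(\phi)=(h\phi-\arg f(\phi))/\pi$, with a continuous argument chosen so that $|J(1)|\le h$. Then $J'$ extends meromorphically to $D(1/4)$, where
\begin{equation}\label{J}
\pi J'(\phi)=h+\frac1{2\ii}\sum_{\zeta\in Z}\Big(\frac1{\phi-\bar\zeta}-\frac1{\phi-\zeta}\Big)+O(\sqrt h),
\end{equation}
and the error term is holomorphic. For real $\phi$ the middle term equals
$$H(\phi)=\sum_{\zeta\in Z}|\operatorname{Im}\zeta|/|\phi-\zeta|^2,$$
whose integral is $O(\sqrt h)$.

Put $\Theta_1=h\phi+\alpha$ and $\Theta_2=\arg(M-e^{-\ii\phi})$. Then
$$(g_h:g_{h+1})=(\sin\Theta_1:\sin(\Theta_1+\phi)),\qquad(1:M)=(\sin\Theta_2:\sin(\Theta_2+\phi)),$$
and $\pi J\equiv\Theta_1-\Theta_2$ modulo $\pi$. Hence
\begin{equation}\label{int}
\text{for }\phi\in I,\quad\theta(\phi)\text{ is an eigenvalue of }\Gamma\iff J(\phi)\in\mathbb Z .
\end{equation}
At an eigenvalue, scale $z$ to agree with the cosine sequence. The Christoffel--Darboux identity, applied from each end, gives
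$$\sum_jk_j\sigma_j^2=k_hb_h\big(\sigma_h\dot\sigma_{h+1}-\sigma_{h+1}\dot\sigma_h-z_h\dot z_{h+1}+z_{h+1}\dot z_h\big)=\frac{k\,(\Theta_1'-\Theta_2')}{2Q\sin^2\alpha},$$
where a dot denotes $d/d\theta$. By (\ref{mult}) and (\ref{headsol}),
\begin{equation}\label{K}
\frac1{m(\theta(\phi))}=C_\Gamma\,w(\phi)J'(\phi),\qquad w(\phi)=\frac{(1-a\cos\phi)(1+b\cos\phi)}{\sin^2\phi}.
\end{equation}
Here $C_\Gamma>0$ does not depend on $\phi$, while $a=2\sqrt Q/(Q+1)\to0$ and $b=2\sqrt Q/(s+t)\le1$. On $I$ the function $w$ lies between positive constants, and $w'/w\le-1$.

Put $P(\phi)=\prod_{\zeta\in Z}(\phi-\zeta)(\phi-\bar\zeta)$. Let $F$ be a polynomial of bounded degree in boundedly many derivatives $J',J'',\ldots$, with coefficients that are holomorphic and bounded on $D(1/4)$. By (\ref{J}), the product of $F$ with a bounded power of $P$ is holomorphic and bounded by $h^{O(1)}$ on $D(1/5)$. We obtain the following zero estimate.

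\medskip
\noindent(Z) {\it If $\Lambda\ge\log h$, and $|F|,|P|\ge e^{-\Lambda}$ at some point of $D(1/10)$, then $F$ has $O(\Lambda)$ zeros in $I$.}

\begin{lem}\label{degree}
There are constants $\kappa>0$, $\nu\in\mathbb N$ and a set $\mathcal G\subseteq I$ with $|\mathcal G|\ge\kappa h$, such that the following holds for each $\phi\in\mathcal G$. The number $\theta(\phi)$ is an eigenvalue of degree at most $\nu$ over $\mathbb Q$, and $|\phi-\zeta|\ge\kappa/\sqrt h$ for all $\zeta\in Z$.
\end{lem}

\begin{proof}
Take a small fixed disc about $1$ on which $|w'|$ is bounded below. Remove the discs of radius $h^{-1/2}$ about the zeros of $P$; they have total area $O(h^{-1/2})$. Averaging over what remains, we find a point at which
$$|P|\ge e^{-O(\sqrt h)},\qquad\sum_{\zeta\in Z}\big(|\phi-\zeta|^{-2}+|\phi-\bar\zeta|^{-2}\big)=O(\sqrt h\log h).$$
There $\pi(wJ')'=hw'+O(\sqrt h\log h)$. By (Z), $(wJ')'$ has $O(\sqrt h)$ zeros in $I$.

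Cut $I$ into intervals of length about $\epsilon/\sqrt h$, for a small constant $\epsilon$. Discard each interval whose concentric triple contains a zero of $(wJ')'$ or the real part of some $\zeta\in Z$. If $\epsilon$ is small enough, at least half of them remain. On each remaining interval $H$ varies by a bounded factor. Since $\int H=O(\sqrt h)$, on at least half of these intervals we have $H=O(\sqrt h)$, and so $\pi J'=h+O(\sqrt h)$.

By (\ref{int}), each such interval gives at least a constant times $\sqrt h$ eigenvalues. They have distinct multiplicities, because $wJ'$ is strictly monotone there. By (\ref{K}), eigenvalues from two such intervals can have the same multiplicity only if the intervals are within $O(h^{-1/2})$ of each other. Keeping a fixed proportion of the intervals, we obtain at least $2\kappa h$ eigenvalues with distinct multiplicities, for some constant $\kappa>0$. No two of them are conjugate. Since $\Gamma$ has at most $3h$ eigenvalues, at least half of them have degree at most $3/\kappa$. Decreasing $\kappa$ if necessary gives the last condition.
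\end{proof}

Put $n=750\nu^2$. Order the functions $J^u\cos^v\phi$ $(0\le u,v<n)$ lexicographically by $(u,v)$, and let $W_l$ denote the Wronskian of the first $l$ of them. Affine substitutions in $J$ and in $\cos\phi$ act triangularly on this list. In particular $W_l$ does not change when a constant is added to $J$, so (Z) applies to $W_l$.

\begin{lem}\label{wron}
For $1\le l\le n^2$, the function $W_l$ has $O(\sqrt h\log^2h)$ zeros in $I$.
\end{lem}

\begin{proof}
Let $D'$ be the disc with centre $\phi_0=1+\ii/20$ and radius $1/40$. By passing to subsequences we may treat two cases separately.

Suppose that $D'$ contains no $\bar\zeta$. By (\ref{J}), $\pi(J-J(\phi_0))/h\to\phi-\phi_0$ uniformly near $\phi_0$. The functions $\phi^u\cos^v\phi$ are linearly independent, so their Wronskians do not vanish identically. Hence $|W_l|$ is bounded below at some fixed point near $\phi_0$. At that point $|P|\ge e^{-O(\sqrt h)}$, and (Z) applies.

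Suppose that $D'$ contains some $\bar\zeta$. Start with this point as centre and with $\varrho=1/h$. If some zero of $P$ has distance between $\varrho h^{-4}$ and $\varrho$ from the centre, put $\varrho'=\varrho h^{-4}/4$. The open discs of radius $2\varrho'$ about that zero and about the centre are disjoint, and they lie in the disc of radius $2\varrho$ about the centre. One of them contains at most half of the zeros of that larger disc. Move to its centre, and replace $\varrho$ by $\varrho'$.

This process stops after $O(\log h)$ steps. We then have a centre $\phi_1$ and a radius $\varrho\ge e^{-O(\log^2h)}$, such that the $\mu\ge1$ zeros of $P$ within $\varrho$ of $\phi_1$ all lie within $\varrho h^{-4}$ of it. Put $\phi=\phi_1+\varrho h^{-2}x$. By (\ref{J}), uniformly near $x=1$,
$$\frac{2\pi\ii}\mu\big(J-J|_{x=1}\big)\to\log x,\qquad\frac{\cos\phi_1-\cos\phi}{\varrho h^{-2}\sin\phi_1}\to x .$$
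The functions $(\log x)^ux^v$ are linearly independent. So at some fixed $x$ near $1$ we have $|W_l|\ge e^{-O(\log^2h)}$ and $|P|\ge e^{-O(\sqrt h\log^2h)}$. Again (Z) applies.
\end{proof}

\begin{prop}\label{large}
No sequence of thick regular near $2d$-gons satisfies (\ref{seq}).
\end{prop}

\begin{proof}
Cut $I$ into $O(h^{3/4})$ intervals of length at most $h^{-3/4}$. Let $I'$ be one of them that contains a point $\phi_1\in\mathcal G$. On the disc of radius $\kappa/(2\sqrt h)$ about $\phi_1$, the function $J$ is holomorphic and $O(h)$, by (\ref{J}). So the $n^2$ functions $J^u\theta^v$ $(0\le u,v<n)$ are bounded there by $N=h^{22n}$. Their Taylor coefficients at $\phi_1$, normalized to this radius, are real and at most $N$ in absolute value.

Put $m=250\nu n$, so that $n^2=3\nu m$. Apply the pigeonhole principle to the $(N+1)^{n^2}$ linear combinations with coefficients in $\{0,\ldots,N\}$. We get a nonzero polynomial $R\in\mathbb Z[x,y]$, of degree less than $n$ in each variable and with coefficients at most $N$ in absolute value, such that the first $m$ normalized Taylor coefficients of $R(J,\theta)$ are $O(N^{2-3\nu})$. Hence on $I'$,
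$$|R(J,\theta)|=O\big(N^{2-3\nu}+N^2h^{-m/5}\big)=o(N^{2-2\nu}).$$

Let $\phi\in\mathcal G\cap I'$. By (\ref{int}), $J(\phi)$ is an integer. So $R(J(\phi),\theta(\phi))$ is an algebraic integer of degree at most $\nu$. Its conjugates are $O(N^2)$, because the conjugates of $\theta(\phi)$ lie in $[-k,k]$. Its norm is therefore $o(1)$, so it equals zero.

By the generalized Rolle theorem, $R(J,\theta)$ has fewer than $n^2$ zeros on any interval on which none of $W_1,\ldots,W_{n^2}$ vanishes. Summing over $I'$ and using Lemma~\ref{wron}, we find $|\mathcal G|=O(h^{3/4}+\sqrt h\log^2h)$. This contradicts Lemma~\ref{degree}.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{main}.}
We first show that $h$ is bounded. Suppose instead that there is a sequence of thick regular near $2d$-gons with $h\to\infty$. For $h>5$ we have $d\le2h$ by Lemma~\ref{tower}, and $s<10(h+2)^2$ by Proposition~\ref{longprop}. By Lemma~\ref{size}, $k\le2s^9$, so $k\le h^{19}$ for large $h$. By Theorem~\ref{bdkm}, $k\to\infty$, and hence $s\to\infty$. This contradicts Proposition~\ref{large}.

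So if $d$ is large, then $d>2h$, and $h\le5$ by Lemma~\ref{tower}. By Proposition~\ref{small} we have $c_2\ge3$, or else $c_2=2$ and $c_3\le3$. In the latter case $c_3=3$, by Lemma~\ref{tower}. By Theorem~\ref{known}, $\Gamma$ is a Hamming graph or a dual polar graph. The last assertion follows from \cite[Theorem~1.1]{tw}. \qed

\end{document}
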